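\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\re}{Re}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Torus}{\mathbb T_{\mathbb F}}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title[Operators into $C_0(L)$ and $C^*$-algebras]{The Bishop--Phelps--Bollob\'as Property and Property B for $C^*$-Algebra Ranges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a locally compact Hausdorff space. We prove that real or complex
$C_0(L)$ has Lindenstrauss's property~B if and only if $L$ has a dense open
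extremally disconnected subset. In that case $(X,C_0(L))$ has the
Bishop--Phelps--Bollob\'as property with the optimal function
$\eta(\eps)=\eps^2/2$ for all $X$. We also prove that no noncommutative
$C^*$-algebra has property~B. The proof shows that real $\ell_2^3$ and complex
$\ell_2^2$ fail property~B, so a finite-rank operator need not be a limit of
norm-attaining operators.
\end{abstract}

\maketitle

\section{Introduction}

Bishop and Phelps~\cite{BP} proved that every bounded functional on a Banach
space is a limit of norm-attaining ones. In the quantitative form due to
Bollob\'as~\cite{Bol}, the new functional attains its norm close to any
prescribed point at which the old one nearly does.

Lindenstrauss~\cite{Lin} found that the density statement can fail for
operators. A Banach space $Y$ is said to have \emph{property~B} if, for every
Banach space $X$, the norm-attaining operators are dense in $\LL(X,Y)$. The
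operator form of Bollob\'as's theorem was formulated by Acosta, Aron,
Garc\'ia, and Maestre~\cite{AAGM}.

\begin{definition}[Bishop--Phelps--Bollob\'as property]
A pair $(X,Y)$ of Banach spaces has the \emph{BPBp} if there is a function
$\eta\colon(0,1)\to(0,\infty)$ with the following property. Given
$\eps\in(0,1)$, a norm-one $T\in\LL(X,Y)$, and $x_0\in S_X$ with
$\|Tx_0\|>1-\eta(\eps)$, one can find $S\in\LL(X,Y)$ and $u_0\in S_X$ with
\begin{equation}\label{eq:bpb}
\|S\|=\|Su_0\|=1,\qquad \|u_0-x_0\|<\eps,\qquad \|S-T\|<\eps.
\end{equation}
\end{definition}

If $(X,Y)$ has the BPBp for every $X$, then $Y$ has property~B. The converse
is false in general~\cite{ACKLM}.

For ranges of the form $C(K)$, the BPBp is known under restrictions on the
domain. It holds for Asplund domains, by Aron, Cascales, and
Kozhushkina~\cite{ACK}, and for domains that are themselves spaces of
continuous functions, by Acosta et al.~\cite{ABC} in the real case and Dantas
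and del R\'io~\cite{DR} in the complex case. Some restriction is needed:
Schachermayer~\cite{Sch} showed that $C[0,1]$ fails property~B, and Johnson
and Wolfe~\cite{JW2} gave another metrizable example.

Two conditions on $K$ are known to give the BPBp for all domains. If the
isolated points of $K$ are dense, then $C(K)$ has property $\beta$, and
\cite[Theorem~2.2]{AAGM} applies. The second condition is due to Amrutam,
Dey, Liu, and Monika~\cite[Theorem~1]{ADLM}, whose work is the starting point
of this paper. They proved that statement (ii) of Theorem~\ref{thm:comm}
below holds, over either field, whenever $L$ is compact and extremally
disconnected. We obtain a necessary and sufficient condition.

\begin{maintheorem}\label{thm:comm}
Let $\F$ be $\R$ or $\C$, let $L$ be a nonempty locally compact Hausdorff
space, and write $C_0(L)=C_0(L,\F)$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
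\item $L$ has a dense open extremally disconnected subset.
\item For every Banach space $X$, every $\eps\in(0,1)$, every
$T\in\LL(X,C_0(L))$ with $\|T\|\leq1$, and every $x_0\in S_X$ with
$\|Tx_0\|>1-\eps^2/2$, there are $S\in\LL(X,C_0(L))$ and $u_0\in S_X$
satisfying \eqref{eq:bpb}.
\item $(X,C_0(L))$ has the BPBp for every Banach space $X$.
\item $C_0(L)$ has property~B.
\end{enumerate}
If they fail, then there are a Banach space $X$, of density at most the weight
of $L$, and a norm-one operator $X\to C_0(L)$ at distance at least $1/4$ from
every norm-attaining operator.
\end{maintheorem}

The implication (i)$\Rightarrow$(ii) is a short localization of \cite{ADLM}.
The substance of the theorem is (iv)$\Rightarrow$(i). We next remove
commutativity.

\begin{maintheorem}\label{thm:cstar}
A nonzero complex $C^*$-algebra $\mathcal A$ has property~B if and only if it
is commutative and its spectrum has a dense open extremally disconnected
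subset. In that case $(X,\mathcal A)$ has the BPBp with $\eta(\eps)=\eps^2/2$
for every $X$. If $\mathcal A$ is not commutative, then some rank-two operator
from a separable Banach space into $\mathcal A$ is not a limit of
norm-attaining operators.
\end{maintheorem}

Theorem~\ref{thm:cstar} includes the matrix algebra $M_2(\C)$. It therefore
bears on the long-standing question whether every finite-dimensional space
has property~B or, equivalently, whether every finite-rank operator is a
limit of norm-attaining operators; see Kadets, L\'opez, Mart\'in, and
Werner~\cite{KLMW}. Finite-dimensional polyhedral spaces have
property~B~\cite{Lin}. Gowers~\cite{Gow} proved that $\ell_2$ does not, and
Acosta~\cite{Aco} extended this to all infinite-dimensional strictly convex
spaces. Mart\'in~\cite{Mar} found a compact operator that cannot be
approximated by norm-attaining ones. We know of no earlier example of finite
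rank.

\begin{maintheorem}\label{thm:euclid}
Let $E$ be the real space $\ell_2^3$ or the complex space $\ell_2^2$. There
are a separable Banach space $X$ over the same field and $P\in\LL(X,E)$ such
that $\|S-P\|>1/100$ for every norm-attaining $S\in\LL(X,E)$.

Moreover, $C_0(L,H)$ fails property~B whenever $L$ is a nonempty locally
compact Hausdorff space and $H$ is a real or complex Hilbert space of real
dimension at least three.
\end{maintheorem}

Thus the result of \cite{ADLM} has no analogue for functions with values in
such a Hilbert space, whatever $L$ is. Our method does not decide whether the
real plane $\ell_2^2$ has property~B; see Remark~\ref{rem:plane}.

\section{Notation and Preliminaries}\label{sec:pre}

The scalar field $\F$ is $\R$ or $\C$, and $\Torus$ is its set of unimodular
elements. The symbols $B_X$ and $S_X$ stand for the closed unit ball and the
unit sphere of $X$, and $\LL(X,Y)$ for the bounded linear operators from $X$
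to $Y$. The letter $L$ always denotes a nonempty locally compact Hausdorff
space.

For a Banach space $Z$, let $c_0(Z)$ be the space of null sequences
$v=(v_n)_{n\geq1}$ in $Z$ with the supremum norm. We write $z\mathbf e_n$ for
the sequence with $z$ in position $n$ and zeros elsewhere. Define a
contraction $Q\colon c_0(Z)\to Z$ by
\[
Qv=\sum_{n\geq1}2^{-n}v_n.
\]
Both of our domain spaces are built from $Q$. The relevant fact is that every
$v\in B_{c_0(Z)}$ has a coordinate with $\|v_n\|\leq1/2$, which can be
perturbed without leaving the ball. This use of $c_0$ goes back to
Lindenstrauss~\cite{Lin}, and related ideas appear in \cite{Gow,Aco,Mar}.

A topological space is \emph{extremally disconnected} if each of its open
subsets has open closure. We need the following dichotomy.

\begin{lemma}\label{lem:dichotomy}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $L$ has a dense open extremally disconnected subset, then every
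nonempty open subset of $L$ contains a nonempty compact open extremally
disconnected set.
\item Otherwise, $L$ has a nonempty open subset $U$ none of whose nonempty
open subsets is extremally disconnected.
\end{enumerate}
\end{lemma}

\begin{proof}
For open sets $G$ and $V$ we have $\overline G\cap V=\overline{G\cap V}\cap V$.
It follows that extremal disconnectedness passes to open subspaces and to
unions of open subspaces. Hence $L$ has a largest open extremally disconnected
subset $D$, possibly empty. If $D$ is not dense, take
$U=L\setminus\overline D$.

Suppose that $D$ is dense and that $O$ is nonempty and open. Choose a nonempty
open set $G$ whose closure is compact and contained in $O\cap D$. Then
$\overline G$ is open in $D$, so it is open in $L$ and extremally
disconnected.
\end{proof}

The next lemma exploits the second alternative. It is a local form of Amir's
theorem~\cite{Amir} that $K$ has a dense open extremally disconnected subset
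whenever $C(K)$ is injective. The argument with disjointly supported functions
is in the spirit of \cite{Amir,IS}.

\begin{lemma}\label{lem:no-extension}
Let $U$ be as in Lemma~\ref{lem:dichotomy}\textup{(ii)}. There is a closed
subspace $Z$ of $\ell_\infty(L)$, containing $C_0(L)$ and of density at most
the weight of $L$, with the following property. If $V\subseteq U$ is nonempty
and open and $c>0$, then no $R\in\LL(Z,C_0(L))$ satisfies
\begin{equation}\label{eq:lower}
|(Rf)(s)|\geq c\quad\text{for all $s\in V$ and $f\in C_0(L)$ with
$f(s)=\|f\|=1$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a base of nonempty open sets for $U$ whose cardinality is
at most the weight of $L$. Each $B\in\mathcal B$ has an open subset $G_B$ such
that $B\cap\overline{G_B}$ is not open. Put $G_B'=B\setminus\overline{G_B}$.
Then $G_B$ and $G_B'$ are disjoint open sets, and some $p_B\in B$ lies in the
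closure of both. Let $Z$ be the closed span of the functions $f$ and
$f1_{G_B}$, where $f\in C_0(L)$ and $B\in\mathcal B$. The weight of $L$ is
infinite and bounds the density of $C_0(L)$, so it bounds the density of $Z$.

Suppose that $R$ satisfies \eqref{eq:lower}. We construct nonempty open sets
$V=V_0\supseteq V_1\supseteq\cdots$ and functions $g_k\in B_Z$ such that $g_k$
vanishes outside $V_{k-1}\setminus V_k$ and $|Rg_k|>c/3$ on $V_k$.

Given $V_{k-1}$, choose $B\in\mathcal B$ with $B\subseteq V_{k-1}$. Choose a
continuous $f\colon L\to[0,1]$ with compact support in $B$ and $f(p_B)=1$.
Since $|(Rf)(p_B)|\geq c$, one of the functions $f1_{G_B}$ and $f-f1_{G_B}$,
which we call $g_k$, satisfies $|(Rg_k)(p_B)|\geq c/2$. The first function
vanishes on $G_B'$ and the second on $G_B$. Let $G$ be the corresponding set
for $g_k$, and put $V_k=\{s\in G:|(Rg_k)(s)|>c/3\}$. This open set is nonempty
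because $p_B\in\overline G$ and $Rg_k$ is continuous. The construction is
complete.

Fix $n$ and $s\in V_n$. Choose $\lambda_k\in\Torus$ with
$\lambda_k(Rg_k)(s)>c/3$ for $k\leq n$. The $g_k$ are disjointly supported,
so $\|\sum_{k\leq n}\lambda_kg_k\|\leq1$. Hence $\|R\|\geq nc/3$ for every
$n$, which is impossible.
\end{proof}

\section{Proof of the commutative theorem}\label{sec:comm}

Let $U$ and $Z$ be as in Lemma~\ref{lem:no-extension}. We construct an
operator whose norm-attaining approximants would produce an operator $R$ of
the forbidden kind.

\begin{lemma}\label{lem:comm-example}
Give $X=C_0(L)\times c_0(Z)$ the norm
\[
\|(g,v)\|=\max\{\|g-Qv\|_\infty,\|v\|\}.
\]
Let $\phi\colon L\to[0,1]$ be continuous, with compact support in $U$ and
$\|\phi\|=1$. Define $T\colon X\to C_0(L)$ by $T(g,v)=\phi g$. Then $X$ is a
Banach space, $\|T\|=2$, and $\|S-T\|\geq1/2$ for every norm-attaining
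$S\in\LL(X,C_0(L))$.
\end{lemma}

\begin{proof}
We have $\|g\|\leq2\|(g,v)\|$. Thus the norm is equivalent to the product
norm, and $\|T\|\leq2$. For $v=\sum_{n\leq m}\phi\,\mathbf e_n$ and
$g=(2-2^{-m})\phi$ we get $\|(g,v)\|=1$ and $\|T(g,v)\|=2-2^{-m}$. Hence
$\|T\|=2$.

Suppose that $S$ attains its norm at $x=(g,v)\in S_X$ and that
$\eps:=\|S-T\|<1/2$. Choose $p\in L$ with $|(Sx)(p)|=\|S\|$. Then
\[
2\phi(p)\geq|(Tx)(p)|\geq\|S\|-\eps\geq2-2\eps,
\]
so $\phi(p)\geq1-\eps$. In particular, $p\in U$.

Fix $n$ with $\|v_n\|\leq1/2$, and put $d(f)=(f,2^nf\mathbf e_n)$ for
$f\in C_0(L)$. Adding $d(f)$ to $x$ does not change $g-Qv$. Therefore
$x+2^{-n-1}\lambda d(f)\in B_X$ whenever $\|f\|\leq1$ and $\lambda\in\Torus$.
Applying $S$, evaluating at $s$, and maximizing over $\lambda$, we obtain
\begin{equation}\label{eq:flat}
|(Sd(f))(s)|\leq2^{n+1}\bigl(\|S\|-|(Sx)(s)|\bigr)
\qquad(s\in L,\ \|f\|\leq1).
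\end{equation}

Define $R\in\LL(Z,C_0(L))$ by $Rz=S(0,2^nz\mathbf e_n)$. Then
$Rf=Sd(f)-S(f,0)$ for $f\in C_0(L)$. If $f(s)=\|f\|=1$, then $\|(f,0)\|=1$,
so $|(S(f,0))(s)|\geq\phi(s)-\eps$. By \eqref{eq:flat},
\[
|(Rf)(s)|\geq\phi(s)-\eps-2^{n+1}\bigl(\|S\|-|(Sx)(s)|\bigr).
\]
The right side is continuous in $s$, does not depend on $f$, and is at least
$1-2\eps>0$ at $p$. Thus \eqref{eq:lower} holds with $c=(1-2\eps)/2$ on an
open neighborhood $V\subseteq U$ of $p$. This contradicts
Lemma~\ref{lem:no-extension}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Assume (i), and let $X$, $\eps$, $T$, and $x_0$ be as in (ii). By
Lemma~\ref{lem:dichotomy}, the nonempty open set
$\{s:|(Tx_0)(s)|>1-\eps^2/2\}$ contains a nonempty compact open extremally
disconnected set $V$. Define $T_1\colon X\to C(V)$ by $T_1x=(Tx)|_V$. By
\cite[Theorem~1]{ADLM}, statement (ii) holds for $V$. Hence there are
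$S_1\in\LL(X,C(V))$ and $u_0\in S_X$ with $\|S_1\|=\|S_1u_0\|=1$,
$\|u_0-x_0\|<\eps$, and $\|S_1-T_1\|<\eps$. Let $Sx$ equal $S_1x$ on $V$ and
$Tx$ on $L\setminus V$. Since $V$ is compact and open, $S$ maps $X$ into
$C_0(L)$, and it satisfies \eqref{eq:bpb}. This proves (ii).

The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) follow from the
definitions. If (i) fails, then Lemmas~\ref{lem:dichotomy},
\ref{lem:no-extension}, and~\ref{lem:comm-example} apply. The operator $T/2$
from Lemma~\ref{lem:comm-example} shows that (iv) fails and proves the last
assertion.
\end{proof}

\begin{remark}
The bound $\eps^2/2$ is optimal for every $L$ satisfying (i), by the example
in \cite[Remark~1]{ADLM}. Take $X=\ell_\infty^2$, $x_0=(1-\eps,1)$, and
$Tz=f(z)1_V$, where $V$ is nonempty, compact, and open and
$f=(\eps/2,1-\eps/2)\in\ell_1^2$. Then $\|T\|=1$ and $\|Tx_0\|=1-\eps^2/2$.
If $\|u_0-x_0\|<\eps$, then the first coordinate of $u_0$ has modulus less
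than one. A norm-one functional attaining its norm at such a unit vector has
the form $(0,b)$ with $|b|=1$. It is at distance at least $\eps$ from both $f$
and $0$, so \eqref{eq:bpb} cannot hold.
\end{remark}

\begin{remark}
Metrizable extremally disconnected spaces are discrete. Hence, for compact
metrizable $K$, the space $C(K)$ has property~B exactly when the isolated
points of $K$ are dense. If they are not, the failure occurs for a separable
domain. The theorem also shows that $\ell_\infty/c_0$ fails property~B.
Indeed, $\beta\mathbb N\setminus\mathbb N$ is not extremally disconnected, and
each of its nonempty open subsets contains a clopen copy of the whole space.
\end{remark}

\section{Proofs of the Euclidean and noncommutative theorems}\label{sec:euclid}

Let $E=\F\times\C$ with the Euclidean norm $|\cdot|$. As a Hilbert space over
$\F$, this is $\ell_2^3$ if $\F=\R$ and $\ell_2^2$ if $\F=\C$. The inner
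product $\langle a,t\rangle$ is linear in $a$, and we put
$a\cdot t=\re\langle a,t\rangle$. Derivatives, the Laplacian $\Delta$, and the
complement $t^\perp$ all refer to the real inner product $a\cdot t$.

The unit ball of our domain will be a family of convex bodies in $E$, each
close to $B_E$. Norm attainment will bound the radii of curvature of one of
these bodies from above, while a constraint on the Laplacian bounds their sum
from below. Together these bounds force the body to be nearly round at the
norming point. We then destroy the roundness without losing norm attainment.
For a second-order description of norm attainment in Hilbert ranges, see
also~\cite{KLMW}.

\begin{definition}
Let $W$ be the space of $C^2$ functions $w\colon E\setminus\{0\}\to\F$ such
that $w(\lambda t)=\overline\lambda w(t)$ for all $\lambda\in\F\setminus\{0\}$.
For $w\in W$, put
\[
q_w(t,\xi)=\frac{d^2}{dr^2}w(t+r\xi)\Big|_{r=0},\qquad
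N_t(w)=\max_{\xi\in S_E}|q_w(t,\xi)|,\qquad
N(w)=\max_{t\in S_E}N_t(w).
\]
Let $\|w\|_*$ be the maximum of the three quantities
\[
|w(t)|,\qquad|\Delta w(t)|,\qquad
|q_w(t,\mu\xi)-\overline\mu^{\,2}q_w(t,\xi)|
\]
over all $t,\xi\in S_E$ and $\mu\in\Torus$.
\end{definition}

The third quantity vanishes when $\F=\R$. By homogeneity, polarization, and
Taylor's formula, $\max_{S_E}|w|+N(w)$ is equivalent to the $C^2$ norm on the
shell $1/2\leq|t|\leq3/2$. With this norm $W$ is a separable Banach space, and
$\|\cdot\|_*$ is a continuous norm on it. In this section $Z$ denotes the
completion of $(W,\|\cdot\|_*)$.

The function $t\mapsto N_t(w)$ is continuous. It is invariant under $\Torus$,
because $q_w(\lambda t,\lambda\xi)=\overline\lambda q_w(t,\xi)$ for
$\lambda\in\Torus$. Given $t$ and $\xi$, we can choose $\mu\in\Torus$ so that
$\overline\mu^{\,2}q_w(t,\xi)$ is real. This gives
\begin{equation}\label{eq:real-part}
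N_t(w)\leq\max_{\xi\in S_E}|\re q_w(t,\xi)|+\|w\|_*\qquad(t\in S_E).
\end{equation}

We first show that $\|\cdot\|_*$ does not control second derivatives, even
locally. The proof uses the classical logarithmic cutoff of a harmonic
polynomial, which shows that the Laplacian does not dominate the Hessian in
the supremum norm; compare de Leeuw and Mirkil~\cite{dLM}.

\begin{lemma}\label{lem:bump}
Let $t_0\in S_E$, let $O$ be an open subset of $S_E$ containing $\Torus t_0$,
and let $\delta>0$. There is $\psi\in W$ such that
\[
\nabla\psi(t_0)=0,\qquad N_{t_0}(\psi)=1,\qquad N(\psi)\leq5/4,\qquad
\|\psi\|_*\leq\delta,
\]
and $N_t(\psi)=0$ for $t\in S_E\setminus O$.
\end{lemma}

\begin{proof}
The definitions are invariant under $\F$-linear isometries of $E$, so we may
assume that $t_0=(1,0)$. Write $t=(\tau,\zeta)$ and $\xi=(\xi_1,\xi_2)$ in
$\F\times\C$. Put $\rho(\zeta)=\re(\zeta^2)$ if $\F=\R$, and
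$\rho(\zeta)=\overline\zeta^{\,2}$ if $\F=\C$. In both cases
\begin{equation}\label{eq:rho}
\rho(1)=1=-\rho(i),\qquad|\rho(\zeta)|\leq|\zeta|^2,\qquad
\rho(\lambda\zeta)=\overline\lambda^{\,2}\rho(\zeta)\quad(\lambda\in\F).
\end{equation}
Fix a smooth $\chi\colon\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$
on $[2,\infty)$. For $k\geq1$, define
\[
\omega(t)=\frac{\rho(\zeta)}{2\overline\tau},\qquad
\chi_k(t)=\chi\Bigl(\frac1k\log\frac{|\tau|}{|\zeta|}\Bigr),\qquad
\psi_k=\chi_k\omega.
\]
Here $\chi_k=1$ where $\zeta=0$, and $\chi_k=\psi_k=0$ where $\tau=0$. Then
$\psi_k\in W$, it agrees with $\omega$ near $\{\zeta=0\}$, and it vanishes
outside the closed cone $\Gamma_k=\{|\zeta|\leq e^{-k}|\tau|\}$. Hence
$\nabla\psi_k(t_0)=0$ and $q_{\psi_k}(t_0,\xi)=\rho(\xi_2)$, so
$N_{t_0}(\psi_k)=1$. The compact sets $\Gamma_k\cap S_E$ decrease to
$\Torus t_0$, so they lie in $O$ for large $k$.

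Let $t\in\Gamma_k\cap S_E$ with $\zeta\neq0$, and let $\xi\in S_E$. Since
$|\tau|\geq1/2$, there is a constant $C$, independent of $k$, $t$, and $\xi$,
such that
\begin{gather*}
|\omega(t)|\leq C|\zeta|^2,\qquad\|\nabla\omega(t)\|\leq C|\zeta|,\qquad
\Bigl|q_\omega(t,\xi)-\frac{\rho(\xi_2)}{\overline\tau}\Bigr|\leq C|\zeta|,\\
\|\nabla\chi_k(t)\|\leq\frac{C}{k|\zeta|},\qquad
\|\nabla^2\chi_k(t)\|\leq\frac{C}{k|\zeta|^2}.
\end{gather*}
As $|\zeta|\leq e^{-k}$, the product rule gives
\[
q_{\psi_k}(t,\xi)=\frac{\chi_k(t)}{\overline\tau}\,\rho(\xi_2)+O(1/k)
\]
uniformly for $t\in\Gamma_k\cap S_E$ and $\xi\in S_E$. When $\zeta=0$, this
holds with no error term. By \eqref{eq:rho}, the main term is a quadratic form
in $\xi$ with trace zero, and it is multiplied by $\overline\mu^{\,2}$ when
$\xi$ is replaced by $\mu\xi$. Also $\psi_k\to0$ uniformly on $S_E$. Thus
$\|\psi_k\|_*\to0$. The main term has modulus at most
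$1/|\tau|\leq(1+e^{-2k})^{1/2}$, so $N(\psi_k)\to1$. Take $\psi=\psi_k$ with
$k$ large.
\end{proof}

\begin{definition}\label{def:X}
Let $X=\{(a,w,v)\in E\times W\times c_0(Z):Qv=100w\}$, with the norm
\[
\|(a,w,v)\|=\max\Bigl\{\max_{t\in S_E}|\langle a,t\rangle+w(t)|,\ 2N(w),\
\|v\|\Bigr\}.
\]
Define $P\colon X\to E$ by $P(a,w,v)=a$.
\end{definition}

For $x=(a,w,v)\in X$ we have
\begin{equation}\label{eq:small}
\|w\|_*\leq\|x\|/100\qquad\text{and}\qquad|a|\leq1.01\,\|x\|.
\end{equation}
It follows that the norm is equivalent to the product norm on the closed
subspace $X$ of $E\times W\times c_0(Z)$. Hence $X$ is a separable Banach
space. We identify $a\in E$ with $(a,0,0)$. This embeds $E$ isometrically in
$X$, and $P$ is a projection onto $E$ with $1\leq\|P\|\leq1.01$.

For $w\in W$ with $N(w)\leq1/2$, put $h_w(t)=|t|-\re w(t)$, $h_w(0)=0$, and
\[
K_w=\Bigl\{a\in E:\max_{t\in S_E}|\langle a,t\rangle+w(t)|\leq1\Bigr\}
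=\{a\in E:a\cdot t\leq h_w(t)\text{ for all }t\in E\}.
\]
The two descriptions agree because replacing $t$ by $\lambda t$ multiplies
$\langle a,t\rangle+w(t)$ by $\overline\lambda$.

The function $h_w$ is positively homogeneous of degree one. Therefore its
Hessian $M$ at a point $t\in S_E$ satisfies $Mt=0$ and leaves $t^\perp$
invariant. Moreover,
\begin{equation}\label{eq:hessian}
M\xi\cdot\xi=|\xi|^2-\re q_w(t,\xi)\geq|\xi|^2/2\qquad(\xi\in t^\perp).
\end{equation}
Thus $h_w$ is convex on segments that avoid the origin, and by continuity on
all of $E$. Convexity and Euler's identity $\nabla h_w(t)\cdot t=h_w(t)$ give
\begin{equation}\label{eq:gradient}
\nabla h_w(t)\in K_w\qquad(t\neq0).
\end{equation}

The next lemma is the curvature estimate at a norming point.

\begin{lemma}\label{lem:pinch}
Let $H$ be a Hilbert space, and let $S\in\LL(X,H)$ satisfy $\|S\|=1$ and
$\|Sb\|\geq\frac{29}{30}|b|$ for all $b\in E$. Suppose that
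$x=(a,w,v)\in B_X$ and $\|Sx\|=1$. Then $a=\nabla h_w(t)$ for some $t\in S_E$,
and every such $t$ satisfies $N_t(w)\leq1/6$.
\end{lemma}

\begin{proof}
Write $h=h_w$. Define $\nu\in B_E$ by $\nu\cdot b=\re\langle Sb,Sx\rangle$ for
$b\in E$. If $b\in K_w$, then $(b,w,v)\in B_X$, so $\|Sx+S(b-a)\|^2\leq1$.
Expanding the square gives
\begin{equation}\label{eq:touch}
(29/30)^2|b-a|^2\leq2\nu\cdot(a-b)\qquad(b\in K_w).
\end{equation}
This cannot hold for both $b=a+e$ and $b=a-e$ when $e\neq0$. Hence $a$ is a
boundary point of $K_w$, and the nonnegative function $t\mapsto h(t)-a\cdot t$
vanishes at some $t\in S_E$. Its gradient vanishes there, so $a=\nabla h(t)$.

Now let $t\in S_E$ be any point with $a=\nabla h(t)$, and let $M$ be the
Hessian of $h$ at $t$. For $\xi\in t^\perp$ and $r\in\R$, put
$b_r=\nabla h(t+r\xi)$. Then $b_r\in K_w$ by \eqref{eq:gradient}, and
$b_r=a+rM\xi+o(r)$ as $r\to0$. By \eqref{eq:touch}, the function
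$r\mapsto\nu\cdot(a-b_r)$ has a minimum at $0$, so $\nu\cdot M\xi=0$. By
\eqref{eq:hessian}, $M$ maps $t^\perp$ onto itself. Hence $\nu=ct$ for a real
number $c\leq1$.

Euler's identity and Taylor's formula give
\[
t\cdot(a-b_r)=h(t)-h(t+r\xi)+r\,\xi\cdot b_r
=\frac{r^2}{2}M\xi\cdot\xi+o(r^2).
\]
Put $b=b_r$ in \eqref{eq:touch}, divide by $r^2$, and let $r\to0$. We obtain
\[
(29/30)^2|M\xi|^2\leq c\,M\xi\cdot\xi\leq M\xi\cdot\xi\qquad(\xi\in t^\perp).
\]
Thus every eigenvalue $m_j$ of $M|_{t^\perp}$ is at most $1+\kappa$, where
$\kappa=(30/29)^2-1=59/841$.

The Hessian of $\re w$ at $t$ annihilates $t$. By \eqref{eq:hessian}, its
eigenvalues on $t^\perp$ are the numbers $1-m_j\geq-\kappa$. There are at most
three of them, and their sum is $\re\Delta w(t)\leq1/100$ by \eqref{eq:small}.
Hence each has modulus at most $2\kappa+1/100$. By \eqref{eq:real-part} and
\eqref{eq:small}, we conclude that $N_t(w)\leq2\kappa+2/100<1/6$.
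\end{proof}

Combining the last two lemmas shows that no such norming point exists.

\begin{lemma}\label{lem:never}
Let $H$ be a Hilbert space. If $S\in\LL(X,H)$ is nonzero and
$\|Sb\|\geq\frac{29}{30}\|S\|\,|b|$ for all $b\in E$, then $S$ does not attain
its norm.
\end{lemma}

\begin{proof}
We may assume that $\|S\|=1$. Suppose that $\|Sx\|=1$ for some
$x=(a,w,v)\in B_X$. By Lemma~\ref{lem:pinch}, there is $t_0\in S_E$ with
$a=\nabla h_w(t_0)$ and $N_{t_0}(w)\leq1/6$. The open set
$O=\{t\in S_E:N_t(w)<1/4\}$ therefore contains $\Torus t_0$. Fix $n$ with
$\|v_n\|\leq1/2$, and let $\psi$ be given by Lemma~\ref{lem:bump} with
$\delta=2^{-n}/40$. Put
\[
w_\pm=w\pm\psi/5,\qquad v_\pm=v\pm20\cdot2^n\psi\,\mathbf e_n,\qquad
x_\pm=(a,w_\pm,v_\pm).
\]

We claim that $x_\pm\in B_X$. First, $Qv_\pm=100w_\pm$, and $\|v_\pm\|\leq1$
by the choice of $n$ and $\delta$. Second, $N_t(w_\pm)\leq1/4+1/4$ for
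$t\in O$, while $N_t(w_\pm)=N_t(w)\leq1/2$ for $t\in S_E\setminus O$. Thus
$2N(w_\pm)\leq1$. Third, $\nabla\psi(t_0)=0$, so $a=\nabla h_{w_\pm}(t_0)$,
and this point belongs to $K_{w_\pm}$ by \eqref{eq:gradient}. The claim
follows.

Since $x=(x_++x_-)/2$, we must have $\|Sx_+\|=\|Sx_-\|=1$. Apply
Lemma~\ref{lem:pinch} to $x_+$ and to $x_-$, with $t=t_0$. This gives
\[
\frac25=N_{t_0}(w_+-w_-)\leq N_{t_0}(w_+)+N_{t_0}(w_-)\leq\frac13,
\]
a contradiction.
\end{proof}

We pass from Hilbert spaces to other ranges by composing with suitable
contractions.

\begin{lemma}\label{lem:transfer}
Let $J\colon E\to Y$ be a linear isometry into a Banach space. Suppose that
for each $y\in Y$ there are a Hilbert space $H$, a linear contraction
$\pi\colon Y\to H$, and $c\geq0$ such that $\|\pi y\|=\|y\|$ and
$\|\pi Jb\|=c|b|$ for all $b\in E$. Then $\|S-JP\|>1/100$ for every
norm-attaining $S\in\LL(X,Y)$.
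\end{lemma}

\begin{proof}
Suppose that $\|S-JP\|\leq0.01$ and that $S$ attains its norm at $x\in S_X$.
Choose $\pi$ and $c$ for $y=Sx$. Then $\pi S$ attains its norm at $x$, and
\[
0.99\leq\|S\|=\|\pi S\|\leq1.01c+0.01.
\]
Hence $c>0.9$, and so
\[
30(c-0.01)-29(1.01c+0.01)=0.71c-0.59>0.
\]
For $b\in E$ it follows that
$\|\pi Sb\|\geq(c-0.01)|b|\geq\frac{29}{30}\|\pi S\|\,|b|$. This contradicts
Lemma~\ref{lem:never}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Let $X$ and $P$ be as in Definition~\ref{def:X}. The first assertion is
Lemma~\ref{lem:transfer} with $Y=E$ and with $J$ and $\pi$ the identity.

For the second, regard $E$ as a subspace of $H$ and fix a norm-one function
$\phi\in C_0(L)$. Define $J\colon E\to C_0(L,H)$ by $(Jb)(s)=\phi(s)b$. Given
$y\in C_0(L,H)$, let $\pi$ be evaluation at a point $s$ with
$\|y(s)\|=\|y\|$. Lemma~\ref{lem:transfer} applies with $c=|\phi(s)|$.
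\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cstar}]
The commutative case is Theorem~\ref{thm:comm}, by the Gelfand
representation. Suppose that $\mathcal A$ is not commutative, and take
$\F=\C$.

We use the classical fact that $\mathcal A$ contains an element $u$ with
$\|u\|=1$ and $u^2=0$. To see it, take an irreducible representation $\sigma$
of dimension at least two and orthonormal vectors $\xi_1,\xi_2$. Kadison's
transitivity theorem gives $g=g^*$ and $z$ in $\mathcal A$ with
$\sigma(g)\xi_1=\xi_1$, $\sigma(g)\xi_2=-\xi_2$, and $\sigma(z)\xi_2=\xi_1$.
Then $g_+zg_-$ has square zero, and it is nonzero because
$\sigma(g_+zg_-)\xi_2=\xi_1$. Normalizing it gives $u$.

Put $|u|=(u^*u)^{1/2}$. Since $(|u|u)^*(|u|u)=(u^2)^*u^2=0$, we have $|u|u=0$.
Define $J\colon E\to\mathcal A$ by $J(b_1,b_2)=b_1|u|+b_2u$. Then
\[
(Jb)^*(Jb)=|b|^2u^*u\qquad(b\in E),
\]
so $J$ is an isometry. Given $y\in\mathcal A$, choose a state $\varphi$ with
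$\varphi(y^*y)=\|y\|^2$. Let $\pi$ be the canonical map of $\mathcal A$ into
the GNS space of $\varphi$, so that $\|\pi z\|^2=\varphi(z^*z)$ for all $z$.
Then $\pi$ is a contraction, $\|\pi y\|=\|y\|$, and
$\|\pi Jb\|=\varphi(u^*u)^{1/2}|b|$. By Lemma~\ref{lem:transfer}, the rank-two
operator $JP$ is not a limit of norm-attaining operators.
\end{proof}

\begin{remark}\label{rem:plane}
A von Neumann algebra has property~B if and only if it is abelian, because
abelian von Neumann algebras have extremally disconnected spectra. A nonzero
complex Hilbert space has property~B if and only if it is one-dimensional.
Among real Hilbert spaces, only the plane remains undecided. Our construction
does not apply to it: Lemma~\ref{lem:bump} needs a nonzero quadratic form of
trace zero on $t^\perp$, and there is none when $t^\perp$ is a line.
\end{remark}

\end{document}
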